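\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newcommand{\K}{\mathbb{K}}
\newcommand{\ot}{\otimes}
\newcommand{\p}{\partial}
\newcommand{\lon}{\longrightarrow}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\grt}{\mathfrak{grt}}
\newcommand{\LB}{\mathcal{L}\mathit{ieb}}
\newcommand{\DY}{\mathcal{DY}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\HG}{\mathsf{HG}}
\newcommand{\bG}{\overline{\mathsf{G}}}
\newcommand{\hG}{\widehat{\mathsf{G}}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\Graphs}{\mathsf{Graphs}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\sip}{\smallskip}

\begin{document}
\sloppy

\title{Drinfeld associators and universal quantizations of Lie bialgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Etingof--Kazhdan construction is a bijection between Drinfeld associators and equivalence classes of universal quantizations of Lie bialgebras.
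\end{abstract}
\maketitle

\section{\bf Introduction}

A universal quantization of Lie bialgebras is a set of formulas, built from the bracket and the cobracket without using traces, which deforms the enveloping algebra of any Lie bialgebra into a quantum group. The problem of finding one was posed by Drinfeld \cite{D2} and solved by Etingof and Kazhdan \cite{EK1,EK2}. Other constructions were given later in \cite{En,Ta,Se,MW3}. The Etingof--Kazhdan quantization $Q_\Phi$ depends on a Drinfeld associator $\Phi$, so that one gets a map
\begin{equation}\label{EK}
\{\text{associators}\}\lon \{\text{universal quantizations}\}/\text{equivalence},\qquad \Phi\mapsto [Q_\Phi].
\end{equation}
One would like to know whether different associators give different quantizations, and whether every quantization comes from an associator.

\sip

The closest result is due to Merkulov and Willwacher, who raise both questions in \cite{MW2}. Using the oriented graph complex \cite{W2,MW1}, they prove that universal quantizations form a torsor over the Grothendieck--Teichm\"uller group. The two sets in \eqref{EK} can therefore be identified once base points are chosen. However, their action is built from graph cocycles, and the resulting identification is not shown to be the map \eqref{EK}. The torsor property alone would allow this map to be constant. As far as we know, neither its injectivity nor its surjectivity has been proven.

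\sip

One difficulty is that any two associators become twist equivalent as soon as non-horizontal chord diagrams are allowed \cite{D1,LM}. The braided categories attached to finite-dimensional doubles thus do not distinguish them, and a proof of injectivity has to exploit the absence of traces. We answer both questions affirmatively.

\subsection{Main Theorem}\label{main}
{\em Over any field of characteristic zero the map \eqref{EK} is a bijection. Under this bijection the action of the unipotent outer automorphisms of the prop of Lie bialgebras on quantizations becomes Drinfeld's action of $GRT_1$ on associators.}

\sip

In particular, $Q_\Phi$ is equivalent to a universal quantization with coefficients in a subfield only if $\Phi$ itself has coefficients in that subfield. For example, the multiple zeta values cannot be removed from the quantization given by the Knizhnik--Zamolodchikov associator.

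\sip

The main step is to determine all universal operations on a tensor product of $n$ Drinfeld--Yetter modules. They form the zeroth cohomology of a complex $\sC_n$, the universal Chevalley--Eilenberg complex of the double, which is defined in \S 2. Enriquez \cite{En} showed that the algebra $U(\ft_n)$ of horizontal chord diagrams embeds into the algebra of these operations. We show that there is nothing else.

\subsection{Theorem}\label{operations}
{\em For every $n\geq 1$ the cohomology of $\sC_n$ is concentrated in degree zero, and the natural map $U(\ft_n)\to H^0(\sC_n)$ is an isomorphism.}

\sip

The proof adapts the idea by which Merkulov, Willwacher and Wolff \cite{MWW}, building on \cite{Me}, compare the oriented graph complex with Kontsevich's one. They allow the sinks of an oriented graph to be white as well as black. The resulting complex is acyclic because every oriented graph has a sink. On the other hand, the graphs in which the two colours interact cancel, and the white vertices form undirected graphs. We apply this to graphs drawn on $n$ lines. The new feature is that a white and a black graph can now coexist, one above the other. In place of a quasi-isomorphism one then obtains a Koszul duality between oriented graphs with lines and Kontsevich's model of the little disks operad.

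\sip

In \S 3 we replace $\sC_n$ by a complex of oriented graphs, following the pattern of \cite{MV,MW1,Z}. The 2-coloured complex is introduced in \S 4, where Theorem \ref{operations} is proven. The Main Theorem is deduced in \S 5. Surjectivity uses in addition a dimension count from \cite{W1,W2,MW1}. We do not compare the isomorphism with $GRT_1$ given by the Main Theorem with the one obtained in those papers.

\subsection{Some notation}
The ground field $\K$ has characteristic zero. The Lie algebra $\ft_n$ has generators $t_{ij}=t_{ji}$, $1\leq i\neq j\leq n$, and relations $[t_{ij},t_{kl}]=0=[t_{ij},t_{ik}+t_{jk}]$ for distinct indices. A hat over a prop or over $\sC_n$ denotes completion, and repeated coordinate indices are summed over. Whenever a differential preserves some underlying graph, we label the vertices and edges of that graph without further comment. This is harmless because taking coinvariants of a finite group is exact.

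\section{\bf Recollections on universal quantizations}

\subsection{Drinfeld--Yetter modules}
Let $\DY_n$ be the coloured prop generated by a Lie bialgebra $(\fb,\mu,\delta)$ and Drinfeld--Yetter modules $V_1,\dots,V_n$ over it \cite{ATL2}. Each $V_i$ has an action $\pi:\fb\ot V_i\to V_i$ and a coaction $\pi^*:V_i\to\fb\ot V_i$. The relations are those which, for finite-dimensional $\fb$, say that $\rho=(\pi,\pi^*)$ is a representation of the double $\fd=\fb\oplus\fb^*$. The prop of Lie bialgebras is $\LB=\DY_0$. These props are graded by the {\em weight}, the total number of cobrackets and coactions.

\sip

A morphism in $\DY_n$ is a linear combination of trivalent directed graphs without directed cycles. Put $V=V_1\ot\dots\ot V_n$. Let $\sC_n^j$ be spanned by the morphisms
$$
\wedge^p\fb\ot V\lon \wedge^q\fb\ot V,\qquad p+q=j,
$$
given by graphs in which every connected component involves one of the $V_i$. For $j\leq 1$ this condition is automatic. The Chevalley--Eilenberg differential of $\fd$ with coefficients in $\End(V)$ is given by composition with the structure maps, and it makes $\sC_n$ into a dg algebra with differential $D$. The differential preserves the {\em order}, defined as the weight minus $q$.

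\sip

For $y\in\sC_n^0$ one has $Dy=\rho y-y\rho$, so $H^0(\sC_n)$ is the algebra of universal endomorphisms of the Drinfeld--Yetter module $V$. The invariant element of $S^2\fd$ acting on $V_i\ot V_j$ gives a cocycle $t_{ij}$ of order one, and this defines the map in Theorem \ref{operations}. The cocycles in $\sC_1^1$ are the first order deformations of $\rho$ with $\mu$ and $\delta$ fixed.

\sip

We use superscripts for the substitution of modules and of their tensor products, e.g.\ $\rho^{12}=\rho^1+\rho^2$. The maps $\p:\sC_1\to\sC_2$ and $\p:\sC_2\to\sC_3$ given by
$$
\p c=c^2-c^{12}+c^1,\qquad \p\phi=\phi^{2,3}-\phi^{12,3}+\phi^{1,23}-\phi^{1,2}
$$
commute with $D$ and satisfy $\p^2=0$.

\subsection{Associators}\label{assoc}
An associator is a group-like series $\Phi(t_{12},t_{23})=\sum_k\Phi_k$ satisfying the pentagon and hexagon equations with the braiding $e^{t_{12}/2}$. We use the following results of Drinfeld \cite{D1}. Associators exist over $\K$, and the groups $GT_1$ and $GRT_1$ have commuting simply transitive actions on them. Let $\grt^{(k)}\subset\ft_3$ be the degree $k$ part of the Lie algebra of $GRT_1$. If $\Phi'$ agrees with $\Phi$ below degree $k$, then $\Phi'_k-\Phi_k\in\grt^{(k)}$. For a fixed $\Phi$, every element of $\grt^{(k)}$ occurs in this way.

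\subsection{Quantizations and automorphisms}\label{out}
A {\em universal quantization} is a bialgebra structure on $S(\fb)$ whose structure maps have components in $\widehat{\LB}$. Its weight zero part is required to be $U(\fb)$, and the weight one part of $\Delta-\Delta^{op}$ must restrict to $\delta$ on $\fb$. Two quantizations are {\em equivalent} if they are related by an automorphism of $S(\fb)$ with components in $\widehat{\LB}$ whose weight zero part is the identity.

\sip

Consider the automorphisms $\theta$ of $\widehat{\LB}$ for which $\theta-\mathrm{id}$ raises the weight, and write $\fb^\theta=(\fb,\theta\mu,\theta\delta)$. Let $\Out$ be their group modulo conjugations by automorphisms of the object $\fb$ that are the identity in weight zero. Then $\Out=\exp\prod_{k\geq1}\fo_k$, where $\fo_k$ is the space of derivations of $\LB$ raising the weight by $k$, modulo inner ones. The normal subgroups $\Out_k=\exp\prod_{j\geq k}\fo_j$ have trivial intersection, and $\Out_k/\Out_{k+1}=\fo_k$. We need two known facts.

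\begin{itemize}
\item[(A)] The rule $Q(\fb)\mapsto Q(\fb^\theta)$ is a simply transitive action of $\Out$ on the equivalence classes of universal quantizations. This is the dequantization theorem of \cite{EK2,EE}, which says that $Q_\Phi$ has an inverse given by universal formulas. See also \cite{MW2}.
\item[(B)] One has $\dim\fo_k=\dim\grt^{(k)}$. Indeed, $\fo_k$ is the $k$-loop part of $H^0(\mathsf{OGC}_3)$ by \cite{MW1}. This is the $k$-loop part of $H^0(\mathsf{GC}_2)$ by \cite{W2} or \cite{MWW}, which is $\grt^{(k)}$ by \cite{W1}.
\end{itemize}

\subsection{Tensor equivalences}\label{equiv}
Let $DY_\Phi(\fb)$ be the braided tensor category of Drinfeld--Yetter modules with constraints given by $\Phi$ and $e^{t_{12}/2}$. By \cite{EK6,ATL1} it is equivalent, as a braided tensor category, to the category of admissible Yetter--Drinfeld modules over $Q_\Phi(\fb)$. The equivalence preserves underlying spaces and classical limits. The equivalence, its inverse and its tensor structure are all given by universal formulas, that is, they are defined at the level of props.

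\sip

A {\em universal equivalence of type $(\Phi',\theta,\Phi)$} is a pair $\rho'\in\widehat{\sC}_1^1$, $F\in\widehat{\sC}_2^0$ with the following properties. The elements $\rho'$ and $F$ equal $\rho$ and $1$ in order zero. The element $\rho'$ is a Drinfeld--Yetter structure over $\fb^\theta$. The functor $(V,\rho)\mapsto(V,\rho')$ with tensor structure $F$ is a braided tensor functor $DY_{\Phi'}(\fb)\to DY_\Phi(\fb^\theta)$. In particular
\begin{equation}\label{tensor}
(\rho')^{12}\,F=F\,\big((\rho')^1+(\rho')^2\big),\qquad
\Phi'(t_{12},t_{23})\,F^{12,3}F^{1,2}=F^{1,23}F^{2,3}\,\Phi(t'_{12},t'_{23}),
\end{equation}
where $t'_{ij}$ is built from $\rho'$. Composing the equivalence above for $\Phi'$ with the inverse of the one for $\Phi$ gives the third fact we need.

\begin{itemize}
\item[(C)] If $Q_{\Phi'}(\fb)$ is equivalent to $Q_\Phi(\fb^\theta)$, then there is a universal equivalence of type $(\Phi',\theta,\Phi)$.
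\end{itemize}

\section{\bf Oriented graphs with lines}

In this section we construct quasi-isomorphisms of dg algebras
\begin{equation}\label{zigzag}
\sC_n\longleftarrow\HG_n\longleftarrow\sG_n\lon\bG_n .
\end{equation}

\subsection{Graphs and their differential}
A {\em graph with $n$ lines} is a directed graph with legs and without directed cycles, together with $n$ disjoint labelled directed paths, the {\em lines}, each running from an incoming leg to an outgoing leg. Every connected component must contain a line. The vertices cut the lines into {\em segments}, and we reserve the word {\em edge} for edges off the lines. Vertices off the lines are {\em internal}. Legs off the lines are unlabelled and are called {\em hairs}.

The valence, the inputs and the outputs of a vertex count edges, segments and hairs alike. A vertex with exactly one input and one output is {\em passing}. A graph with $v$ internal vertices, $v'$ vertices on lines and $e$ edges has degree $3v+v'-2e$ and order $e-v$. Thus the degree and the order determine the total number of vertices, and all filtrations by numbers of vertices used below are finite in each degree and order.

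\sip

The signs are best encoded by formulas. Let $x^a,p_a$ be dual coordinates on $\fd[1]$, where now $\fb$ and the $V_i$ are arbitrary finite-dimensional graded vector spaces. We write all formulas as if the coordinates were even, the general case following by the Koszul rule. Let $H(x,p)$ be an odd formal function and $h_i(x,p)$ an odd formal function with values in $\End(V_i)$. Their Taylor coefficients are regarded as independent variables.

A graph stands for the following contraction. Put $H$ at each internal vertex and $h_i$ at each vertex of the $i$-th line, with later vertices multiplied on the left. Each edge acts by $\p_{p_a}$ at its tail and by $\p_{x^a}$ at its head. An incoming hair acts by $\xi^a\p_{x^a}$ and an outgoing hair by $\zeta_a\p_{p_a}$, where $z=(\xi,\zeta)$ is an auxiliary point. Finally set $x=p=0$. In large dimensions distinct non-zero graphs give linearly independent contractions, so identities between graphs can be checked on these formulas.

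\sip

Let $X=\p_{p_a}H\,\p_{x^a}-\p_{x^a}H\,\p_{p_a}$, and define a derivation $d$ by
\begin{equation}\label{dH}
dH=\p_{p_a}H\,\p_{x^a}H,\qquad dh_i=Xh_i+h_i^2 .
\end{equation}
This is the Chevalley--Eilenberg differential of the Lie algebra of Hamiltonians extended by matrix-valued functions. In particular $d^2=0$ and $dX=X^2$. On graphs, $d$ splits a vertex into two vertices joined by an edge or a segment. It never creates a directed cycle.

\subsection{Three complexes}
Let $\HG_n$ consist, in each degree and order, of the formal series of graphs all of whose vertices are at least trivalent and have both an input and an output. This amounts to taking $h_i(0)=0$ and $H$ at least cubic with $H(x,0)=H(0,p)=0$. The differential is $d-[\sum_ih_i(z),\ \cdot\ ]$, where $d$ is extended by $dz=-X(z)$. Setting all graphs that are not trivalent to zero gives the projection $\HG_n\to\sC_n$, up to an overall sign in the differential.

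\sip

Let $\sG_n$ be spanned by the graphs without hairs whose vertices are at least bivalent and not passing. The differential is \eqref{dH} with $H$ at least quadratic and $h_i(0)=0$. It creates no passing vertices, because the terms coming from the two ends of an edge cancel.

Evaluating all vertices at $z$ rather than at $0$ defines a map $\sG_n\to\HG_n$. It is a chain map: the equation $dz=-X(z)$ cancels the terms with a univalent vertex, and the commutator with $h_i(z)$ cancels the remaining terms with a passing vertex on a line.

\sip

Let $\bG_n$ be the quotient of $\sG_n$ by the graphs having a bivalent sink. All three complexes are dg algebras under concatenation of lines, and the maps \eqref{zigzag} are multiplicative.

\subsubsection{\bf Proposition}
{\em The projection $\HG_n\to\sC_n$ is a quasi-isomorphism.}

\begin{proof}
Both sides are complete for the filtration by the number of hairs. In the associated graded of $\HG_n$ only the splitting of vertices remains. Trivalent graphs modulo boundaries give $\sC_n$, by the definition of $\DY_n$. We must show that there is no other cohomology.

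We use Kontsevich's path filtration as in \cite{MV}. Count the directed paths from incoming to outgoing legs, the ends of the lines included. Call an edge or an inner segment {\em short} if it is the only output of its tail or the only input of its head. A splitting never increases the number of paths, and it preserves this number exactly when the new edge or segment is short.

The short edges and segments divide the vertices into trees. Each such tree has a vertex through which all paths from its inputs to its outputs go; these trees are the $\frac12$-graphs of \cite{MV}. The graph obtained by contracting the trees is preserved by the associated graded differential. Hence the associated graded is a direct sum of tensor products of complexes of $\frac12$-graphs with fixed legs.

Since the lines are disjoint, a $\frac12$-graph meets at most one of them. The course of that line is determined by the legs through which it enters and leaves. So each factor is isomorphic to a complex of $\frac12$-graphs without lines. To match the signs, regard $h_i$ as the part of $H$ that is bilinear in an extra pair of variables. These complexes have cohomology only in the degree of trivalent graphs, because the $\frac12$-prop of $\frac12$-Lie bialgebras is Koszul \cite{MV}.
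\end{proof}

\subsubsection{\bf Proposition}
{\em The map $\sG_n\to\HG_n$ is a quasi-isomorphism.}

\begin{proof}
The {\em core} of a graph is obtained by deleting the hairs and then, repeatedly, the univalent vertices. A vertex of the core is a source, a sink, a passing vertex, or else is called {\em regular}. Filter $\HG_n$ by the number of core vertices. For a fixed core, the associated graded is a completed tensor product, over the core vertices, of complexes of forests attached to a vertex. We first compute the cohomology of these.

\sip

Let $T_{in}$ and $T_{out}$ be spanned by the rooted trees that can be attached to a vertex as an input and as an output. We include the single hairs $\xi\in T_{in}$ and $\zeta\in T_{out}$, and grade trees by the number of vertices. Put
$$
A=S(T_{in}\oplus T_{out}),\qquad I=T_{in}A,\qquad J=T_{out}A .
$$
The complexes of forests at a source, a sink, a passing vertex and a regular vertex are dual to $I$, $J$, $I+J$ and $A$ respectively. The dual differential is a derivation of $A$. On a tree it contracts an inner edge, or replaces the tree by the product of its branches, or replaces a vertex whose branches are all hairs by one hair.

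A tree in $T_{in}$ other than $\xi$ is the same thing as a monomial in $I$ with at least two factors, namely the product of its branches. Thus $I/\K\xi$ is the cone of an isomorphism, and $H(I)=\K\xi$. In the same way $H(J)=\K\zeta$. The tree in $T_{out}$ with branches $\xi,\zeta$ has boundary $\pm(\xi\zeta-\zeta)$, so multiplication by $\xi$ is a quasi-isomorphism of $J$. It is zero on $A/I$, and therefore $(A/I)\ot^L_AJ$ is acyclic. It follows that
$$
A/I\ \simeq\ (A/I)\ot_A^L(A/J)\ \simeq\ \K .
$$
The last step holds because, if the differentials are forgotten, $A/I=S(T_{out})$ and $A/J=S(T_{in})$ have no higher Tor over the non-negatively graded algebra $A$. We conclude that $I$, $J$ and $I+J$ have one-dimensional homology, detected by evaluating the vertex at $z$. The complex $A$ has one more class, detected by evaluating the vertex at $0$.

\sip

Hence $\HG_n$ is quasi-isomorphic to its subcomplex $\sG'_n$ spanned by cores in which each vertex is evaluated at $z$ or at $0$, the second choice being allowed only for regular vertices. Filter $\sG_n$ and $\sG'_n$ by the number of vertices that are not passing. The passing vertices form strings, and the associated graded differential lengthens one string.

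Suppose that $\epsilon\in\{0,1,2\}$ of the two ends of a string are evaluated at $z$, where an end of a line counts as evaluated at $z$. A string of length $j$ is sent to an alternating sum of $j+\epsilon$ copies of the string of length $j+1$. This complex is acyclic for $\epsilon=1$. For $\epsilon=0,2$ its cohomology is spanned by the empty string.

Every vertex is connected to the end of a line. So if some vertex is evaluated at $0$, there is a string with $\epsilon=1$. The cohomology of the associated graded is therefore spanned by the cores without passing vertices that are evaluated entirely at $z$, and this is $\sG_n$.
\end{proof}

Following \cite{MWW}, we call the bivalent vertices of a graph in $\sG_n$ {\em inessential} and the others {\em essential}. A {\em link} is a chain of edges that joins essential vertices through inessential ones. Its length is the number of inessential vertices on it.

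\subsubsection{\bf Proposition}
{\em The projection $\sG_n\to\bG_n$ is a quasi-isomorphism.}

\begin{proof}
Filter by the number of essential vertices and then by the number of links of length zero. Links of positive length lie on no directed cycle, so the associated graded is a direct sum of tensor products with one factor for each of them.

Sources and sinks alternate along a link, so there are two links of each length $j\geq1$. The differential adds a vertex at either end, and hence sends each of the two to a signed sum of both links of length $j+1$. As $d^2=0$, it has rank one in every length. The cohomology of the factor is thus spanned by a single combination of the source and the sink of length one, with both coefficients non-zero. This maps isomorphically to the source, which is the only link of positive length in $\bG_n$.
\end{proof}

\section{\bf A 2-coloured complex of graphs with lines}

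\subsection{The complex $\hG_n$}
Call a vertex {\em terminal} if it has no outgoing edges and is either internal or the last vertex of its line. Let $\hG_n$ be spanned by the graphs of $\bG_n$ in which some of the terminal vertices are coloured white. All other vertices are black. Each white vertex lowers the degree by one. The space $\hG_n$ is finite-dimensional in each degree and order.

\sip

In terms of formulas, we put an even function $f(x)$, at least cubic, at the white internal vertices. At a white vertex of the $i$-th line we put an even $\End(V_i)$-valued function $u_i(x)$ with $u_i(0)=1$. Write $\widetilde{\varphi}(x)=\varphi(x,\p_xf)$ and $Y=\widetilde{\p_{p_a}H}\,\p_{x^a}$. We extend \eqref{dH} by
\begin{equation}\label{df}
df=\widetilde H,\qquad du_i=Yu_i-u_i\widetilde{h}_i .
\end{equation}
The first equation is the differential of white vertices in \cite{MWW}. The chain rule gives
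$$
d\widetilde\varphi=\widetilde{d\varphi}-\widetilde{X\varphi}+Y\widetilde\varphi .
$$
Hence $d\widetilde H=0$, $dY=Y^2$ and $d\widetilde h_i=Y\widetilde h_i+\widetilde h_i^2$, and these equations imply $d^2=0$.

The conditions on $f$ and $u_i$ are preserved, since for $\bG_n$ the function $H$ is at least quadratic, $H(x,0)$ is at least cubic and $h_i(0)=0$. Terms with a passing vertex cancel as before. On graphs, \eqref{df} replaces a white vertex by a tree with exactly one black vertex.

Thus $\hG_n$ is a complex containing $\bG_n$. Concatenation of lines makes it a right dg $\bG_n$-module.

\subsubsection{\bf Proposition}\label{acyclic}
{\em The complex $\hG_n$ is acyclic in every positive order.}

\begin{proof}
Filter by the total number of vertices. The remaining terms of the differential are $df=H(x,0)$ and $du_i=-h_i(x,0)$, which make a white vertex black. Once the uncoloured graph is fixed, each terminal vertex contributes a two-dimensional acyclic tensor factor. A graph of positive order has a vertex and has no directed cycles, so it has a terminal vertex.
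\end{proof}

\subsection{The white graphs}\label{white}
Let $\Graphs_2(n)$ be Kontsevich's complex of undirected graphs with $n$ labelled external vertices. Its internal vertices are at least trivalent and have degree $2$, its edges have degree $-1$, and every component contains an external vertex. The differential splits vertices. As before, the order is the number of edges minus the number of internal vertices.

By \cite{Ko,LV} its cohomology $e_2(n)$ is the homology of the space of $n$ distinct points in the plane. The part $e_2(n)_k$ of order $k$ lies in degree $-k$, and
\begin{equation}\label{poincare}
\sum_k \dim e_2(n)_k\,s^k=\prod_{j=1}^{n-1}(1+js).
\end{equation}
A basis of $e_2(n)_1$ is given by the single edges joining two different external vertices.

\sip

We allow tadpoles in $\Graphs_2(n)$. This does not change the cohomology, by the following argument from \cite{W1}. The graphs with tadpoles span a direct summand, because double edges vanish. Filter it by the number of vertices other than trivalent internal vertices with a tadpole. The remaining differential replaces a tadpole at one of the counted vertices by an edge leading to such a trivalent vertex. This gives an acyclic Koszul complex at every counted vertex that carries either of the two.

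\sip

For a graph in $\hG_n$, let $\omega$ be the sum of $\mathrm{val}(v)-2$ over the white vertices $v$. The same sum over all vertices equals twice the order. So a term of \eqref{df} with black vertex $v$ lowers $\omega$ by $\mathrm{val}(v)-2$, while \eqref{dH} preserves $\omega$. We obtain a filtration of $\hG_n$, finite in each order, whose part $\omega=0$ is $\bG_n$.

\subsubsection{\bf Proposition}\label{page}
{\em The cohomology of the associated graded of $\hG_n$ is $e_2(n)\ot H(\bG_n)$. The summand $e_2(n)_k\ot H(\bG_n)$ has $\omega=2k$.}

\begin{proof}
In the associated graded the black vertices split as in $\bG_n$, and the equations \eqref{df} become
\begin{equation}\label{grd}
df=\tfrac12B^{ab}\,\p_{x^a}f\,\p_{x^b}f,\qquad du_i=B^{ab}\,\p_{x^a}f\,\p_{x^b}u_i .
\end{equation}
Here $B^{ab}=\p_{p_a}\p_{p_b}H(0)$ is the inessential vertex. Call a link {\em mixed} if it joins a black essential vertex to a white one. The differential preserves the number of mixed links.

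\sip

The summand spanned by the graphs with a mixed link is acyclic. To see this, filter it by the number of essential vertices. The remaining differential replaces an edge $v\to v'$ between essential vertices by the link $v\leftarrow\bullet\to v'$. A mixed link has exactly two states,
$$
v\to\circ\qquad\text{and}\qquad v\leftarrow\bullet\to\circ .
$$
Both are allowed whatever the other links are, since a white vertex lies on no directed cycle. The differential sends the first state to the second, so a mixed link contributes an acyclic tensor factor.

\sip

A graph without mixed links is the concatenation of a graph in $\bG_n$ with a graph whose essential vertices are all white. In the latter, read each link $\circ\leftarrow\bullet\to\circ$ as an undirected edge of degree $-1$. Read the white vertex of the $i$-th line as the $i$-th external vertex, which is isolated if the line has no white vertex. Then \eqref{grd} becomes the differential of $\Graphs_2(n)$. So this summand is the complex $\Graphs_2(n)\ot\bG_n$.
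\end{proof}

\subsection{Proof of Theorem \ref{operations}}
Write $H^j_w$ for the cohomology of $\bG_n$ in degree $j$ and order $w$. In order zero it is $\K$, placed in degree zero. We show by induction on $w$ that $H^j_w=0$ for $j>0$, and that $H^0_w=H^0_1\cdot H^0_{w-1}$.

\sip

Let $w\geq1$. By Proposition \ref{acyclic} the connecting homomorphism
$$
H^{j-1}(\hG_n/\bG_n)_w\lon H^j_w
$$
is an isomorphism. By Proposition \ref{page} its source is computed by a spectral sequence with first page
$$
\bigoplus_{k\geq1}e_2(n)_k\ot H^\bullet_{w-k}.
$$
By the induction hypothesis this page lies in degrees $\leq-1$. Hence $H^j_w=0$ for $j>0$. The part of the page of degree $-1$ is $e_2(n)_1\ot H^0_{w-1}$.

For $w=1$ the whole page is $e_2(n)_1$. So $\dim H^0_1=\binom n2$, and the basis of $e_2(n)_1$ lifts to elements $\tau_{ij}\in\hG_n$ with $d\tau_{ij}\in\bG_n$. For general $w$, let $y$ run over the cocycles in $\bG_n$ of degree $0$ and order $w-1$. The elements $\tau_{ij}y$ are cocycles in $\hG_n/\bG_n$, and their leading terms span the degree $-1$ part of the page. They therefore span $H^{-1}(\hG_n/\bG_n)_w$. Thus the products $(d\tau_{ij})y$ span $H^0_w$, which completes the induction.

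\sip

By \eqref{zigzag} the same statements hold for $\sC_n$, which has no elements of negative degree. So $H(\sC_n)$ is concentrated in degree zero and is generated by its part of order one. This part has dimension $\binom n2$, and hence is spanned by the linearly independent elements $t_{ij}$. The map $U(\ft_n)\to H^0(\sC_n)$ is therefore onto.

Finally, take Euler characteristics in Propositions \ref{acyclic} and \ref{page}. Together with \eqref{poincare} this gives
$$
\sum_w\dim H^0_w\,s^w=\prod_{j=1}^{n-1}(1-js)^{-1}.
$$
The right-hand side is the Hilbert series of $U(\ft_n)$ \cite{Koh}, so the map is an isomorphism. \hfill$\square$

\section{\bf Proof of the Main Theorem}

\subsection{The linearized problem}
For $k\geq1$ we consider triples $(\eta,\phi,\psi)$ of the following kind. The element $\eta$ is a derivation of $\DY_1$ raising the weight by $k$, the element $\phi\in\sC^0_2$ has order $k$, and $\psi\in\grt^{(k)}$. Let $Z_k$ be the vector space of those triples that satisfy
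$$
D\phi=\p(\eta\rho),\qquad \p\phi=\psi .
$$
Note that $\eta$ restricts to a derivation of $\LB$.

\subsubsection{\bf Lemma}\label{linear}
{\em Let $(\eta,\phi,\psi)\in Z_k$.
\begin{itemize}
\item[(i)] If $\eta$ vanishes on $\LB$, then $\psi=0$. Moreover $\eta\rho=Dy$ and $\phi=\p y+\lambda t_{12}$ for some $y\in\sC_1^0$ of order $k$ and some $\lambda\in\K$, where $\lambda=0$ unless $k=1$.
\item[(ii)] If the restriction of $\eta$ to $\LB$ is inner, then $\psi=0$.
\end{itemize}}

\begin{proof}
(i) The element $\eta\rho$ is a first order deformation of $\rho$ with $\mu$ and $\delta$ fixed, hence a cocycle. By Theorem \ref{operations} for $n=1$ we have $\eta\rho=Dy$. Then $\phi-\p y$ is a cocycle, so $\phi-\p y=\lambda t_{12}^k$ by the same theorem for $n=2$. Therefore
$$
\psi=\lambda\big(t_{23}^k-(t_{13}+t_{23})^k+(t_{12}+t_{13})^k-t_{12}^k\big),
$$
and by the theorem for $n=3$ this equation holds in $U(\ft_3)$. For $k=1$ the right-hand side vanishes. For $k\geq2$ pass to the abelianization $\K[t_{12},t_{13},t_{23}]$. The Lie element $\psi$ maps to zero, while the expression in parentheses does not. Hence $\lambda=0$.

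(ii) The inner derivation defined by a morphism $a:\fb\to\fb$ extends to a derivation $\eta_a$ of $\DY_1$. The element $\eta_a\rho$ is obtained by composing the $\fb$-leg of $\rho$ with $\pm a$, so $\p(\eta_a\rho)=0$. Thus $(\eta_a,0,0)\in Z_k$, and subtracting this triple reduces us to (i).
\end{proof}

Let $\fo'_k\subset\fo_k$ be the image of $Z_k$. By (ii) the rule $[\eta]\mapsto\psi$ is a well-defined linear map
$$
\ell_k:\fo_k'\lon\grt^{(k)} .
$$

\subsubsection{\bf Proposition}\label{leading}
{\em Suppose that there is a universal equivalence of type $(\Phi',\theta,\Phi)$, where $\theta-\mathrm{id}$ raises the weight by at least $k$. Then $\Phi'$ and $\Phi$ agree below degree $k$. Moreover the class $[\theta]\in\fo_k$ lies in $\fo'_k$, and $\ell_k[\theta]=\Phi'_k-\Phi_k$.}

\begin{proof}
Let $(\rho',F)$ be the equivalence. Assume that for some $j\leq k$ the elements $\rho'-\rho$, $F-1$ and $\Phi'-\Phi$ have no terms of order less than $j$. This holds for $j=1$.

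The pair $(\theta,\rho')$ defines an endomorphism of $\widehat{\DY}_1$. Its component raising the weight by $j$ is a derivation $\eta$. Let $\phi$ be the part of $F$ of order $j$, and put $\psi=\Phi'_j-\Phi_j\in\grt^{(j)}$. The elements $t'_{12}-t_{12}$ and $t'_{23}-t_{23}$ have order greater than $j$. So the equations \eqref{tensor} in order $j$ say exactly that $(\eta,\phi,\psi)\in Z_j$. If $j=k$, we are done.

If $j<k$, then $\eta$ vanishes on $\LB$. Lemma \ref{linear}(i) gives $\psi=0$ and provides $y$ and $\lambda$. Put $g=1+y$ and replace the equivalence by
$$
\big(\,g\rho'g^{-1},\ \ e^{-\lambda t_{12}}\,g^{12}F\,(g^1g^2)^{-1}\big).
$$
This is again a universal equivalence of the same type. Indeed, $g$ is an isomorphism of functors. The element $e^{-\lambda t_{12}}$ is a braided tensor structure on the identity functor, because it is symmetric and $t_{12}+t_{13}+t_{23}$ is central in $\ft_3$. The new pair satisfies our assumption with $j+1$ in place of $j$.
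\end{proof}

\subsection{Injectivity}
Suppose that $Q_{\Phi'}$ and $Q_\Phi$ are equivalent. By (C) there is a universal equivalence of type $(\Phi',\mathrm{id},\Phi)$. Proposition \ref{leading} applies for every $k$, so $\Phi'=\Phi$.

\subsection{Surjectivity}
For two associators let $\theta(\Phi',\Phi)\in\Out$ be the element that takes $[Q_\Phi]$ to $[Q_{\Phi'}]$. It exists and is unique by (A). We prove the following two statements by induction on $k$.
\begin{itemize}
\item[(a)] If $\Phi'$ and $\Phi$ agree below degree $k$, then $\theta(\Phi',\Phi)\in\Out_k$.
\item[(b)] One has $\fo'_k=\fo_k$, and $\ell_k$ is bijective.
\end{itemize}

For (a), suppose that $\theta(\Phi',\Phi)\in\Out_j$ with $j<k$. By (C) and Proposition \ref{leading}, $\ell_j$ sends its class to $\Phi'_j-\Phi_j=0$. Since $\ell_j$ is injective by induction, $\theta(\Phi',\Phi)\in\Out_{j+1}$. Starting from $j=1$, this proves (a).

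For (b), recall that every element of $\grt^{(k)}$ has the form $\Phi'_k-\Phi_k$ for a pair as in (a). So $\ell_k$ is onto by (C) and Proposition \ref{leading}. Now (b) follows from the equality of dimensions (B).

\sip

Let $Q$ be any universal quantization. We construct associators $\Phi^{(k)}$ with $[Q]\in\Out_k\cdot[Q_{\Phi^{(k)}}]$, starting from an arbitrary $\Phi^{(1)}$. Suppose that $[Q]=\theta\cdot[Q_{\Phi^{(k)}}]$ with $\theta\in\Out_k$. Choose $\Phi^{(k+1)}$ so that it agrees with $\Phi^{(k)}$ below degree $k$ and exceeds it by $\ell_k[\theta]$ in degree $k$. By (a), (b) and Proposition \ref{leading}, the elements $\theta(\Phi^{(k+1)},\Phi^{(k)})$ and $\theta$ are congruent modulo $\Out_{k+1}$. Hence $[Q]\in\Out_{k+1}\cdot[Q_{\Phi^{(k+1)}}]$.

The sequence $\Phi^{(k)}$ converges to an associator $\Phi$. By (a) we have $[Q]\in\Out_k\cdot[Q_\Phi]$ for all $k$. The action is free and $\bigcap_k\Out_k$ is trivial, so $[Q]=[Q_\Phi]$.

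\subsection{The two actions}
Transport the action of $\Out$ to associators along the bijection \eqref{EK}, and let $\Phi'=\theta\cdot\Phi$. By (C) there is a universal equivalence of type $(\Phi',\theta,\Phi)$.

An element $\gamma\in GT_1$ changes the associativity constraint by the image of an element of the pro-unipotent pure braid group on three strands \cite{D1}. Braided tensor functors intertwine the braid group actions. So the same pair is a universal equivalence of type $(\gamma\Phi',\theta,\gamma\Phi)$.

By (C) there is also one of type $(\theta\cdot(\gamma\Phi),\theta,\gamma\Phi)$. Composing the first with the inverse of the second gives one of type $(\gamma\Phi',\mathrm{id},\theta\cdot(\gamma\Phi))$. By Proposition \ref{leading},
$$
\gamma(\theta\cdot\Phi)=\theta\cdot(\gamma\Phi).
$$
Thus $\Out$ acts on associators through the centralizer of $GT_1$, which is $GRT_1$ by \S\ref{assoc}. Both $\Out$ and $GRT_1$ act simply transitively, so they coincide as groups of transformations. This proves the Main Theorem. \hfill$\square$

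\end{document}
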